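\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}

\title{Collapse of arbitrarily many travelling solitons at a point\\ for the 2D wave map system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider wave maps from $\R^{1+2}$ to $\Sp$, with no symmetry assumption. Take finitely many Lorentz transforms of harmonic maps of degree $\pm1$, with a common value at infinity and arbitrary distinct speeds. We construct $C^\infty$ data whose solution blows up in finite time, at a single point, by concentrating exactly these solitons. Moreover, several prescribed families of solitons can share the same smooth radiation.

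As a consequence, the rest mass lost at a singularity is not quantized. Also, a smooth wave map can have arbitrarily many continuations past blow up, all of which satisfy the local conservation of energy and momentum.
\end{abstract}

\section{Introduction}

This paper is about the singularities of wave maps from $\R^{1+2}$ to $\Sp$ when no symmetry is imposed. We show that, starting from smooth data, any number of solitons with arbitrary distinct speeds can collapse at the same point of space-time. We also show that the map left behind does not determine which solitons collapsed.

Harmonic maps govern the large data theory of this equation. For equivariant solutions, Struwe \cite{Str} showed that a singularity must concentrate a harmonic map, and C\^ote, Kenig and Merle \cite{CKM} proved scattering for corotational solutions below the energy of the first harmonic map. Sterbenz and Tataru \cite{ST} removed the symmetry from both statements; the bubble is then a Lorentz transform of a harmonic map. According to the soliton resolution conjecture, a solution which is singular at the origin is the sum of a regular part, called the radiation, and of finitely many such solitons, concentrating along lines $x=\ell_jt$. For equivariant maps, where all the speeds $\ell_j$ vanish, this is proved in \cite{DKMM,JL}. Without symmetry, Grinis \cite{Gri} obtained the decomposition inside the light cone along a sequence of times. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained it for energies just above the threshold, where there is a single soliton.

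It is a separate question to decide which decompositions occur. Equivariant solutions blowing up with one bubble were constructed in \cite{KST,RS,RR,JLR}, and the solutions of \cite{KST} were perturbed outside the symmetry class in \cite{KMS}. Trees of concentric bubbles were constructed in \cite{JK,KP}. As far as we know, in every finite time singularity in the literature on this equation, all the bubbles have the same speed. The work closest to ours is that of Kadar \cite{Kad} on the quintic wave equation in $\R^{1+3}$. He constructs solitons with prescribed speeds which collapse at one point at a polynomial rate. His solutions have finite regularity on the light cone in general, and are smooth for well chosen configurations. Multi-solitons in infinite time for the critical wave equation in dimension 5 are due to Martel and Merle \cite{MM}.

We construct the solutions from the singular time, by the compactness method of Merle \cite{Mer}. The approximate solution alternates elliptic corrections near the solitons and wave corrections away from them, an idea of Krieger, Schlag and Tataru \cite{KST}. As in \cite{JLR} and in the work of Pillai \cite{Pil}, a free wave is chosen to drive the scales. Our energy estimate uses a virial correction, as in \cite{RSz,Jen}, and a multiplier which follows each soliton, as in \cite{MM}.

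Two further ingredients give the result. First, one free wave can have prescribed Taylor expansions, to finite order, along several timelike rays at once (Lemma \ref{jets}). This cancels the interactions between the solitons, so that no modulation is needed. Second, the scale we choose vanishes to infinite order at the singular time, which makes the solutions smooth across the light cone.

Let us describe the setting precisely. Greek indices range over $0,1,2$ and are raised with $\eta=\mathrm{diag}(1,-1,-1)$, and $\Box=\partial^\alpha\partial_\alpha$. A wave map is a solution $u(t,x)\in\Sp\subset\R^3$ of
\begin{equation}\label{wm}
\Box u+(\partial^\alpha u\cdot\partial_\alpha u)\,u=0 .
\end{equation}
Smooth solutions conserve the degree, and the energy and momentum
\[ E=\frac12\int(|u_t|^2+|\nabla u|^2)\,dx,\qquad P=-\int u_t\cdot\nabla u\,dx . \]
The basic harmonic map is
\[ Q(y)=\frac{(2y,\,|y|^2-1)}{1+|y|^2},\qquad Q(\infty)=p=(0,0,1). \]
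Its energy is $4\pi$, and we orient $\Sp$ so that its degree is $1$. Up to translation and scaling, the harmonic maps of degree $\pm1$ with limit $p$ are the maps $Q(Oy)$, $O\in O(2)$.

\subsection{Statement of the result}

{\bfseries Notations and Assumptions:}

\medskip

Fix $J\ge1$, pairwise distinct speeds $\ell_1,\dots,\ell_J\in\R^2$ with $|\ell_j|<1$, and $O_1,\dots,O_J\in O(2)$. Set
\[ \gamma_j=(1-|\ell_j|^2)^{-1/2},\qquad
\Lambda_jy=O_j\Big(y+\frac{\gamma_j^2}{1+\gamma_j}(\ell_j\cdot y)\ell_j\Big),\qquad Q_j(y)=Q(\Lambda_jy). \]
The soliton $Q_j(x-\ell_jt)$ solves (\ref{wm}). It has energy $4\pi\gamma_j$, momentum $4\pi\gamma_j\ell_j$ and degree $\det O_j$. The scales will be
\[ \lambda(t)=e^{-(\log t)^2},\qquad \lambda_j(t)=\lambda(t/\gamma_j). \]
Finally, fix a partition $\q A$ of $\{1,\dots,J\}$. Each $A\in\q A$ is a family of solitons, and the reader may first think of the partition with a single element. We place the singularity at the origin and approach it from $t>0$.

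\begin{thm}\label{th1}
There exist $T>0$, a map $u^*\in C^\infty(\R^2,\Sp)$ equal to $p$ outside a compact set, and for each $A\in\q A$ a solution $u_A$ of (\ref{wm}), of class $C^\infty$ on $([0,T]\times\R^2)\setminus\{(0,0)\}$, with the following properties.
\begin{enumerate}
\item[(i)] For $|x|\ge t$, $u_A$ coincides with the smooth wave map whose data at $t=0$ is $(u^*,0)$.
\item[(ii)] As $t\to0^+$, in $(\dot H^1\cap L^\infty)\times L^2$,
\[ (u_A,\partial_tu_A)(t)=(u^*,0)+\sum_{j\in A}\Big(Q_j-p,\ -\frac{\ell_j\cdot\nabla Q_j}{\lambda_j(t)}\Big)\Big(\frac{x-\ell_jt}{\lambda_j(t)}\Big)+o(1). \]
\end{enumerate}
The energy of $u^*$ can be taken arbitrarily small.
\end{thm}

We say that a solution \emph{concentrates} $(E,P,d)$ if the integrals over $\{|x|\le t\}$ of its densities of energy, momentum and degree tend to $E$, $P$ and $d$ as $t\to0$. For a sum of solitons with a common speed, the rest mass $(E^2-|P|^2)^{1/2}$ is a multiple of $4\pi$. General singularities obey no such rule.

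\begin{cor}\label{cor1}
Let $d\in\mathbb Z$ and $E>|P|$. Assume that $(E^2-|P|^2)^{1/2}$ is larger than $4\pi|d|$ if $|d|\ge2$, than $12\pi$ if $|d|=1$, and than $8\pi$ if $d=0$. Then some wave map with $C^\infty$ data, constant outside a compact set, blows up at a single point and concentrates $(E,P,d)$ there.
\end{cor}

Because $u^*$ does not depend on $A$, the conservation laws cannot select a continuation past the singularity.

\begin{cor}\label{cor2}
For every $n\ge1$ there exist $T>0$ and $n$ distinct finite energy weak solutions of (\ref{wm}) on $[-T,T]\times\R^2$ such that:
\begin{itemize}
\item they coincide for $t<0$, and are $C^\infty$ except at the origin;
\item their energy, momentum and degree are the same at all times $t\ne0$;
\item their stress-energy tensors are divergence free in the sense of distributions, across the origin as well.
\end{itemize}
\end{cor}

\begin{nb}
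For $|d|\ge2$, Corollary \ref{cor1} is optimal apart from the case of equality. Indeed, for $|\ell|<1$, completing the square gives
\[ \tfrac12(|u_t|^2+|\nabla u|^2)+u_t\cdot(\ell\cdot\nabla u)\ge(1-|\ell|^2)^{1/2}|\partial_1u\times\partial_2u|. \]
Integrating and optimizing in $\ell$, we see that $(E^2-|P|^2)^{1/2}\ge4\pi|d|$ is necessary.
\end{nb}

\begin{nb}
Constructions starting from the singular time usually give finite regularity across the light cone (see the discussion in \cite{KK}). Here both the data and the radiation are $C^\infty$, for every configuration, and $\|\nabla u_A(t)\|_{L^\infty}$ grows faster than any power of $1/t$.
\end{nb}

\begin{nb}
We do not treat equal speeds or bubbles of higher degree, and we make no claim of stability. Some restriction on the degree is to be expected when the radiation is smooth: by \cite{JYZ}, a $k$-equivariant solution with $k\ge2$ cannot blow up with smooth radiation.
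\end{nb}

\section{Variational results and the linearized operator}

Let $q$ be a smooth map into $\Sp$. A \emph{section} over $q$ is an $\R^3$-valued function $v$ with $v\cdot q=0$. Let $\Pi_q$ be the orthogonal projection on $q^\perp$, and $D_\alpha=\Pi_q\partial_\alpha$. Then
\begin{equation}\label{curv}
\partial_\alpha v=D_\alpha v-(v\cdot\partial_\alpha q)q,\qquad
[D_\alpha,D_\beta]v=(v\cdot\partial_\beta q)\partial_\alpha q-(v\cdot\partial_\alpha q)\partial_\beta q .
\end{equation}
For $|v|\le1/2$, set $\sigma=(1-|v|^2)^{1/2}$ and $u=v+\sigma q$. The left-hand side of (\ref{wm}) is orthogonal to $u$, and $\Pi_q$ is injective on $u^\perp$. So $u$ is a wave map if and only if $\q W(v)=0$, where
\[ \q W(v)=\Pi_q\big(\Box u+(\partial^\alpha u\cdot\partial_\alpha u)u\big)=\Pi_q\Box q+\q Lv+\q N(v), \]
\begin{align*}
\q Lv&=D^\alpha D_\alpha v-(v\cdot\partial_\alpha q)\partial^\alpha q+(\partial^\alpha q\cdot\partial_\alpha q)v,\\
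\q N(v)&=(\sigma-1)\Pi_q\Box q+2\partial^\alpha\sigma\,\partial_\alpha q+(\partial^\alpha u\cdot\partial_\alpha u-\partial^\alpha q\cdot\partial_\alpha q)v .
\end{align*}
We have $\partial\sigma=-v\cdot Dv/\sigma$ and $\partial u=Dv+\sigma\partial q+(\partial\sigma-v\cdot\partial q)q$. Hence $\q N(v)$ is a finite sum of products of components of the form
\begin{equation}\label{terms}
v\,v\,\Pi_q\Box q,\qquad v\,v\,\partial^\alpha q\,\partial_\alpha q,\qquad v\,\partial^\alpha q\,D_\alpha v,\qquad v\,D^\alpha v\,D_\alpha v,
\end{equation}
with coefficients which are smooth functions of $v$. These formulas hold in every inertial frame.

Write $\jb y=(1+|y|^2)^{1/2}$. Since $\partial_iQ\cdot\partial_kQ=4\jb y^{-4}\delta_{ik}$, the spatial part of $\q L$ for $q=Q$ is
\[ L=-D_1^2-D_2^2-4\jb y^{-4}. \]
Let $I$ be the rotation by $\pi/2$ of $Q^\perp$ such that $I\partial_1Q=\partial_2Q$. It commutes with $D$, and (\ref{curv}) gives $[D_1,D_2]=-4\jb y^{-4}I$. Integrating by parts, we obtain the classical identity
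\begin{equation}\label{bog}
\int\big(|D_yh|^2-4\jb y^{-4}|h|^2\big)dy=\int|D_1h+ID_2h|^2dy
\end{equation}
for compactly supported $H^1$ sections. The form is degenerate, but it controls a weighted gradient without any orthogonality condition.

\begin{lem}\label{coer}
Let $\lambda,\beta>0$, $\rho=(\lambda^2+|x|^2)^{1/2}$, $V=4\lambda^2\rho^{-4}$ and $m=\min(\beta\rho,1)$. Let $B$ be a disc centered at $0$ of radius larger than $1/\beta$. Every smooth section $h$ over $Q(x/\lambda)$ satisfies
\[ \int_B\big(|D_xh|^2-V|h|^2\big)dx\ge\int_B\Big(\frac12m^2|D_xh|^2-20\beta^2|h|^2\Big)dx . \]
\end{lem}

\begin{proof}
The function $\zeta=1-m^2$ has compact support in $B$, and $|\nabla\zeta|\le2\beta m$. By (\ref{bog}), rescaled and applied to $\zeta h$,
\[ \int_B\zeta^2(|D_xh|^2-V|h|^2)\ge-\int_B\big(4\beta m|h||D_xh|+4\beta^2|h|^2\big)\ge-\int_B\Big(\frac12m^2|D_xh|^2+12\beta^2|h|^2\Big). \]
On the other hand $m^2\le1-\zeta^2\le2m^2$ and $m^2V\le4\beta^2$, so that
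\[ (1-\zeta^2)(|D_xh|^2-V|h|^2)\ge m^2|D_xh|^2-8\beta^2|h|^2. \]
We integrate this and add.
\end{proof}

We shall invert $L$ among growing sections. Define
\[ \|h\|_{H^k_b}^2=\sum_{i\le k}\int\jb y^{2(i-b)-2}|D^ih|^2dy . \]
The Sobolev inequality on dyadic annuli gives $|D^ih(y)|\lesssim\jb y^{b-i}\|h\|_{H^{i+2}_b}$.

\begin{lem}\label{inv}
Let $b>2$, $b\notin\mathbb Z$. There is a linear operator $G_b$, bounded from $H^k_{b-2}$ to $H^{k+2}_b$ for every $k$, such that $LG_b=\mathrm{Id}$.
\end{lem}

\begin{proof}
We use the theorem of Lockhart and McOwen \cite{LM}. Consider an elliptic system on a manifold with a cylindrical end, whose coefficients converge with all their derivatives to those of a translation invariant elliptic system. Then it is Fredholm between exponentially weighted Sobolev spaces, provided the weight is not the real part of an indicial root of the limit.

Take an orthonormal frame of $T\Sp$ near $p$, and the variables $(\log|y|,\arg y)$. Then $|y|^2L$ is minus the flat Laplacian, up to lower order terms whose coefficients are $O(|y|^{-1})$ with all their derivatives. The indicial roots are the integers, so $L:H^2_b\to H^0_{b-2}$ is Fredholm.

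An element $h$ of the annihilator of the range lies in $H^0_{-b}$ and solves $Lh=0$. Interior estimates give $|h|+\jb y|Dh|\lesssim\jb y^{-b}$. This decay justifies (\ref{bog}), and so $(D_1+ID_2)h=0$. Let complex numbers act through $I$, and write $h=a\,\partial_1Q$. As $(D_1+ID_2)\partial_1Q=0$, the function $a$ is entire. But $|a|\lesssim\jb y^{2-b}$, hence $a=0$.

Thus $L$ is onto and has a bounded right inverse. Interior estimates on dyadic annuli give the bounds for $k\ge1$.
\end{proof}

The first correction needs slower growth, and we compute it by hand.

\begin{lem}\label{corr}
Let $Z=y\cdot\nabla Q$. There are smooth sections $Y_1,Y_2$ over $Q$ with
\[ LY_1=Z,\qquad LY_2=-Z-y\cdot DZ,\qquad |D^iY_1|+|D^iY_2|\lesssim_i\jb y^{1-i}\log(2+|y|). \]
\end{lem}

\begin{proof}
We have $LZ=0$, so $Y_2=|y|^2Z/4$ works. Let $r=|y|$ and $\phi=|Z|=2r/(1+r^2)$. As $Q$ maps rays to meridians, $D_rZ=(\phi'/\phi)Z$. Hence $L(\mu Z)=-(r\phi^2)^{-1}(r\phi^2\mu')'Z$ for radial $\mu$. Take $Y_1=-\mu Z$, with $\mu(0)=0$ and $\mu'=(r\phi^2)^{-1}\int_0^r\phi(s)^2s\,ds$. This $\mu$ is a smooth function of $r^2$, and $\mu^{(i)}=O(r^{2-i}\log r)$ at infinity.
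\end{proof}

\section{Approximate solutions}

Let $\omega=\lambda'/\lambda=2|\log t|/t$. For all $C,\e>0$ and $k\ge0$, we have as $t\to0$
\begin{equation}\label{lam}
\lambda(Ct)\lesssim\lambda(t)^{1-\e},\qquad t^{-k}+|\omega^{(k)}|\lesssim\lambda^{-\e},\qquad|\omega'|\lesssim\omega^2,\qquad t\omega\to\infty .
\end{equation}
The rest frame of the $j$th soliton has coordinates
\[ t_j=\gamma_j(t-\ell_j\cdot x),\qquad x_j=\Lambda_j(x-\ell_jt). \]
On the ray $\Gamma_j=\{x_j=0,\ t_j>0\}$ we have $t_i/t_j=\gamma_i\gamma_j(1-\ell_i\cdot\ell_j)>1$ for $i\ne j$. Fix $\delta>0$ so small that each cone $U_j'=\{|x_j|\le2\delta t_j,\ t_j>0\}$ lies in $\{|x|<t\}$ and in $\{t_j<t_i\}$ for all $i\ne j$. These cones are then disjoint. Let $U_j=\{|x_j|\le\delta t_j,\ t_j>0\}$.

When working in $U_j$ we use the rest frame and often drop the index $j$. There, $\lambda$ and $\omega$ are evaluated at $t_j$, and $\rho=(\lambda^2+|x_j|^2)^{1/2}$.

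Let $\chi$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Put $\chi_j=\chi(2x_j/(\delta t_j))$, which is supported in $U_j$. For $A\in\q A$, let $q_A$ be the radial projection on $\Sp$ of
\[ p+\sum_{j\in A}\chi\Big(\frac{x_j}{\delta t_j}\Big)\Big(Q\Big(\frac{x_j}{\lambda(t_j)}\Big)-p\Big), \]
where the $j$th term is zero outside $U_j'$. We write $\q W_A$ for the operator $\q W$ associated with $q_A$, and omit $A$ when it is fixed.

Let $R=|(t,x)|$. In this section, functions are smooth on $\{t\ge0,\ 0<R<R_0\}$, for some $R_0>0$ which may depend on the function. We use three classes.
\begin{itemize}
\item $f\in S^a$ if $f$ and all its derivatives are $O(\lambda(R)^{a-\e})$ for every $\e>0$. We set $S^\infty=\bigcap_aS^a$.
\item $f\in S_A^{a,b}$ if the same holds outside $\bigcup_{j\in A}U_j$, and if in $U_j$, $j\in A$,
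\[ |\partial_{t_j}^i\nabla_{x_j}^kf|\lesssim_{i,k,\e}\lambda^{a-\e}\rho^{b-k}\quad\text{for all } i,k\ge0,\ \e>0. \]
\item $S_A^{a,\infty}=\bigcap_bS_A^{a,b}$. It is contained in $S^a$.
\end{itemize}
By (\ref{lam}), it makes no difference whether $\lambda$ is evaluated at $t_j$ or at $R$ in these bounds. For $a>0$, elements of $S^a$ extend smoothly to the origin.

The following rules are immediate. Indices add under products. We have $S^{a+1,b-1}\subset S^{a,b}$, $S^{a,b+1}\subset S^{a,b}$ and $\bigcap_aS^{a,b}=S^\infty$. A derivative lowers $b$ by one, except that $\partial_{t_j}$ costs nothing in $U_j$. An element of $S^{a,b}$ which vanishes in conic neighborhoods of the rays $\Gamma_j$, $j\in A$, belongs to $S^{a,\infty}$. Finally, since $Q$ is harmonic,
\begin{equation}\label{qcl}
q-p\in S^{1,-1},\qquad\partial q\in S^{1,-2},\qquad\Pi_q\Box q\in S^{1,-1}.
\end{equation}

We call a family $(v_A)_{A\in\q A}$ of sections over the $q_A$ \emph{compatible} if the $v_A$ coincide for $|x|\ge t$ and satisfy $\partial_tv_A(0,\cdot)=0$.

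\begin{thm}\label{approx}
There is a compatible family $v_A\in S_A^{1,1}$ such that $\q W_A(v_A)$ belongs to $S^\infty$ and vanishes for $|x|\ge t$. Moreover, in $U_j$ for $j\in A$,
\begin{equation}\label{sharp}
|v_A|+\rho|D_{x_j}v_A|\lesssim\omega^2\rho^2 .
\end{equation}
\end{thm}

\subsection{Preliminary lemmas}

\begin{lem}\label{lip}
Let $v\in S^{1,1}$ and $h\in S^{a,b}$ be sections, with $a,b\ge1$. Then $\q Lh\in S^{a,b-2}$ and
\[ \q W(v+h)-\q W(v)-\q Lh\in S^{a+2,b-2}. \]
\end{lem}

\begin{proof}
The first claim follows from (\ref{qcl}). For the second, note that $h\in S^{1,1}$, and that smooth functions of elements of $S^{1,1}$ lie in $S^{0,0}$. By the mean value formula, $\q N(v+h)-\q N(v)$ is a sum of terms (\ref{terms}) with coefficients in $S^{0,0}$, in which one $v$ is replaced by $h$ and the others by elements of $S^{1,1}$. By (\ref{qcl}), the four types lie in $S^{a+2,b}$, $S^{a+3,b-3}$, $S^{a+2,b-2}$ and $S^{a+2,b}$ respectively.
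\end{proof}

\begin{lem}[Borel summation]\label{borel}
Let $h_n\in S^{a_n,b_n}$. Assume either that $b_n$ is constant and $a_n$ increases strictly to $\infty$, or that $a_n$ is constant, $b_n$ increases strictly to $\infty$ and the $h_n$ are supported in $\bigcup_{j\in A}U_j$. If $r_n\to0$ fast enough, then $h=\sum_n\chi(R/r_n)h_n$ satisfies $h-\sum_{n<N}h_n\in S^{a_N,b_N}$ for every $N$.
\end{lem}

\begin{proof}
Each class is defined by countably many seminorms. Derivatives of order $k$ of $\chi(R/r)$ are $O(R^{-k})$, uniformly in $r$, and on its support $\lambda(R)$ and $\rho$ are $O(r)$. So for $N<n$, every seminorm of $\chi(R/r)h_n$ in $S^{a_N,b_N}$ tends to $0$ with $r$. Choose $r_n$ so that the first $n$ of them are at most $2^{-n}$, for all $N<n$. Then $\sum_{n\ge N}\chi(R/r_n)h_n\in S^{a_N,b_N}$, while $\sum_{n<N}(1-\chi(R/r_n))h_n$ vanishes near the origin.
\end{proof}

The next lemma is what allows us to treat all the solitons independently.

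\begin{lem}[Free waves with prescribed jets]\label{jets}
Let $a>0$. For $1\le j\le J$, let $f_j\in S^a$ be real valued, with $\Box f_j=0$ in a neighborhood of $\Gamma_j$. There is a real valued $g\in S^a$ with $\Box g=0$ and $\partial_tg(0,\cdot)=0$ such that, for every $j$, all derivatives of order $0,\dots,3$ of $f_j-g$ vanish on $\Gamma_j$.
\end{lem}

\begin{proof}
Let $\q F$ be the space of germs at $0^+$ of smooth complex functions of one variable which are $O(\lambda^{a-\e})$ with all their derivatives, for every $\e>0$. It is stable under integration from $0$ and, by (\ref{lam}), under the dilations $([c]F)(t)=F(ct)$, $c>0$.

\emph{Reduction to a system of dilations.} Let $z$ be the complex coordinate of the plane $x_j$. For $0\le n\le3$, let $\q J_{j,n}f$ and $\q J_{j,-n}f$ be the restrictions of $\partial_z^nf$ and $\partial_{\bar z}^nf$ to $\Gamma_j$, as functions of $t_j$. A free wave satisfies $4\partial_z\partial_{\bar z}f=\partial_{t_j}^2f$, so these seven functions determine all its derivatives of order at most $3$ on $\Gamma_j$.

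We look for a sum of plane waves
\[ g_0(t,x)=\sum_{k=1}^{7J}F_k(t+e_k\cdot x), \]
with distinct unit vectors $e_k$, and $F_k\in\q F$ extended by $0$ to negative arguments. In the $j$th frame,
\[ t+e_k\cdot x=c_{jk}\big(t_j+\mathrm{Re}(\xi_{jk}z)\big),\qquad c_{jk}=\gamma_j(1+\ell_j\cdot e_k)>0,\quad|\xi_{jk}|=1 . \]
For fixed $j$ the $\xi_{jk}$ are distinct, since a Lorentz transformation permutes the null directions. The $k$th wave contributes $2^{-|n|}\xi_{jk}^n([c_{jk}]F_k)^{(|n|)}$ to $\q J_{j,n}g_0$. Thus $\q J_{j,n}g_0=\q J_{j,n}f_j$ will follow from
\begin{equation}\label{syst}
\sum_{k=1}^{7J}\xi_{jk}^n\,[c_{jk}]F_k=H_{j,n}\qquad(1\le j\le J,\ |n|\le3),
\end{equation}
where $H_{j,n}\in\q F$ is the $|n|$-fold primitive of $2^{|n|}\q J_{j,n}f_j$. This is a square system over the commutative algebra generated by the dilations. By Cramer's rule, it is solvable if its determinant is invertible on $\q F$.

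\emph{The determinant.} The Laplace expansion along the $J$ blocks of seven rows gives
\[ \det=\sum_\pi\kappa_\pi[c_\pi],\qquad c_\pi=\prod_kc_{\pi(k)k}, \]
where $\pi$ runs over the maps $\{1,\dots,7J\}\to\{1,\dots,J\}$ whose fibers have seven elements. Up to a factor of modulus one, $\kappa_\pi$ is a product of Vandermonde determinants in distinct $\xi_{jk}$. So $\kappa_\pi\ne0$.

Since the speeds are distinct, $(1+\ell_i\cdot e)/(1+\ell_j\cdot e)$ is not constant on the unit circle when $i\ne j$. Hence for $\pi\ne\pi'$, the ratio $c_\pi/c_{\pi'}$ is a nonconstant real analytic function of $(e_k)$. We can therefore fix distinct $e_k$ for which all the $c_\pi$ are different. Factoring out the largest one, we get $\det=\kappa[c](1-K)$, where $\kappa\ne0$ and $K$ is a finite combination of dilations by factors at most $\theta<1$.

For $c'\le1$ and $t<1$ we have $\lambda(c't)\le(c')^{2|\log t|}\lambda(t)$. Let $C$ be the sum of the moduli of the coefficients of $K$. For $F\in\q F$ and $\e\le a/2$, it follows that
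\[ |(K^NF)^{(i)}(t)|\le C_{F,i,\e}\big(C\theta^{a|\log t|}\big)^N\lambda(t)^{a-\e}. \]
For small $t$ we have $C\theta^{a|\log t|}\le1/2$. So $\sum_NK^N$ inverts $1-K$ on $\q F$, and (\ref{syst}) has a solution.

\emph{Conclusion.} By (\ref{lam}), $g_0\in S^a$. The function $g_0(-t,x)$ is also in $S^a$, and vanishes for $|x|\le t$. Hence $g(t,x)=\mathrm{Re}\,(g_0(t,x)+g_0(-t,x))$ has all the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{approx}}

\emph{Step 1: the first correction.} In $U_j$, with $y=x_j/\lambda$, we have $\partial_tq=-\omega Z(y)$ and
\[ \Pi_q\Box q=D_t\partial_tq=-\frac{\lambda''}{\lambda}Z+\omega^2(Z+y\cdot DZ). \]
Also $\q L=\lambda^{-2}L+D_t^2$ there, up to a zeroth order term which is quadratic in $\partial_tq$. Consequently, if a section $h$ satisfies the bounds of $S^{a,b}$ in $U_j$, then
\begin{equation}\label{loc}
\q L(\chi_jh)-\chi_j\lambda^{-2}Lh\in S^{a,b}.
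\end{equation}
Here we used that the terms containing a derivative of $\chi_j$ vanish in a conic neighborhood of $\Gamma_j$. Define
\[ v_A^1=\sum_{j\in A}\chi_j\big(\lambda\lambda''Y_1+(\lambda')^2Y_2\big)(x_j/\lambda). \]
By Lemma \ref{corr}, $v_A^1\in S^{1,1}$, and it satisfies (\ref{sharp}) because $|\lambda''|\lesssim\omega^2\lambda$. This family is compatible. By Lemmas \ref{corr} and \ref{lip} and by (\ref{loc}), $\q W(v^1)$ equals $(1-\sum_{j\in A}\chi_j)\Pi_q\Box q$ modulo $S^{1,1}$. Hence $\q W(v^1)\in S^{1,1}\subset S^{1,1/2}$.

\medskip
Now let $a\ge1$, and assume that $v_A\in S_A^{1,1}$ is a compatible family with $\q W_A(v_A)\in S_A^{a,1/2}$. In Steps 2 and 3, we raise $a$ by one with a compatible correction in $S_A^{a,5/2}$.

\medskip
\emph{Step 2: corrections near the rays.} Suppose that $F=\q W(v)\in S^{a,b-2}$, with $b\in5/2+2\mathbb N$. For $j\in A$, set $\tilde F(t,y)=\lambda^2(\chi_jF)(t,\lambda y)$ in the $j$th frame. This is a section over $Q$, supported in $|y|\le1/\lambda$, and
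\[ |\partial_t^iD_y^k\tilde F|\lesssim\lambda^{a+b-\e}\jb y^{b-2-k}. \]
Therefore $\|\partial_t^i\tilde F\|_{H^k_{b-2}}\lesssim\lambda^{a+b-\e}$, a logarithm being absorbed in $\lambda^{-\e}$. The operator $G_b$ of Lemma \ref{inv} does not depend on $t$, so
\[ h_j=-\chi_j\,(G_b\tilde F)(t_j,x_j/\lambda)\in S^{a,b}. \]
By (\ref{loc}) and Lemma \ref{lip}, $\q W(v+\sum_jh_j)$ equals $(1-\sum_j\chi_j^2)F$ modulo $S^{a,b}$. Hence it belongs to $S^{a,b}$, and we have raised $b$ by two.

We repeat this for $b=5/2,9/2,\dots$ and sum the corrections with Lemma \ref{borel}. The result is a section $h\in S^{a,5/2}$, supported in $\bigcup_{j\in A}U_j$. Comparing with the partial sums by Lemma \ref{lip}, we find $\q W(v+h)\in S^{a,\infty}$. The new family is still compatible, and we call it $v_A$ again.

\medskip
\emph{Step 3: the wave correction.} Let $F_A=\q W_A(v_A)\in S_A^{a,\infty}$ and
\[ F_A'=\Big(1-\sum_{j\in A}\chi\big(x_j/\lambda(t_j)\big)\Big)F_A . \]
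Then $F_A'\in S^a$. Also $F_A-F_A'\in S^\infty$, since $\rho\lesssim\lambda$ on its support. The $F_A'$ coincide for $|x|\ge t$.

Solve $\Box f_A=F_A'$ componentwise, with zero data at $t=0$. On the backward light cone of a point, $R$ is at most $\sqrt2$ times its value at that point. So the Poisson formula, the equation and (\ref{lam}) give $f_A\in S^a$. By finite speed of propagation, the $f_A$ coincide for $|x|\ge t$.

Each $j$ belongs to exactly one $A$, and for this $A$ we have $\Box f_A=0$ near $\Gamma_j$. Lemma \ref{jets}, applied to each component, gives a single free wave $g\in S^a$ such that $f_A-g$ vanishes to fourth order on $\Gamma_j$ whenever $j\in A$. By Taylor's formula, $f_A-g\in S_A^{a,4}$. The sections
\[ h_A=-\Pi_{q_A}(f_A-g)\in S_A^{a,4} \]
form a compatible family.

In $\q Lh_A$, the only term with no derivative of $q$ is $-\Pi_q\Box(f_A-g)=-F_A'$. Every other term contains $\partial q\,\partial(f_A-g)$, $\partial^2q\,(f_A-g)$ or $\partial q\,\partial q\,(f_A-g)$, and so lies in $S^{a+1,1}$ by (\ref{qcl}). Lemma \ref{lip} now gives
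\[ \q W_A(v_A+h_A)\in S_A^{a+1,1}\subset S_A^{a+1,1/2}. \]

\medskip
\emph{Step 4: summation.} Starting from $v_A^1$, we perform Steps 2 and 3 for $a=1,2,\dots$. We sum the corrections with Lemma \ref{borel}, using the same radii $r_n$ for all $A$. As $R$ is even in $t$, we obtain a compatible family $v_A$, with $v_A-v_A^1\in S_A^{1,5/2}$. In particular (\ref{sharp}) holds. By Lemma \ref{lip}, $\q W_A(v_A)\in S_A^{a,1/2}$ for every $a$, that is, $\q W_A(v_A)\in S^\infty$.

\medskip
\emph{Step 5: removing the error outside the cone.} Let $\psi$ be smooth and homogeneous of degree $0$, equal to $1$ for $|x|\ge t$ and to $0$ near all the $U_j'$. Let $\q W_0$ be the operator associated with $q\equiv p$. Fix one $A$, and solve the semilinear wave equation
\[ \q W_0(\psi v_A+k)=\q W_0(\psi v_A)-\psi\q W_A(v_A),\qquad(k,k_t)|_{t=0}=0 . \]
Its coefficients are smooth up to the origin, so it has a smooth solution $k$ near the origin, with values in $p^\perp$. By the mean value formula, $k$ solves a linear wave equation with smooth coefficients and a source in $S^\infty$. Energy estimates on the cones $\{t+|x|\le r\}$ and the Sobolev inequality give $k\in S^\infty$.

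For $|x|\ge t$ we have $\q W_0(v_A+k)=0$. We add $\psi k$ to every member of the family. The properties obtained in Step 4 are preserved, and the errors now vanish for $|x|\ge t$. \qed

\section{Energy estimate}

Fix $A$, let $v=v_A$ be given by Theorem \ref{approx}, and let $\q K=\{|x|\le t\}$. In this section $j$ ranges over $A$, and times are small. Write the differential of $\q W$ at $v$ as
\[ \q Ph=D^\alpha D_\alpha h-Vh+B^\alpha D_\alpha h+Bh,\qquad V=\sum_j\chi_j\,\frac{4\lambda^2}{\rho^4}. \]
Outside the $U_j$, the coefficients $B^\alpha$ and $B$ are bounded. In $U_j$, in the rest frame, we claim that
\begin{equation}\label{B}
|B^0|\lesssim1,\qquad|B^1|+|B^2|\lesssim\omega^2\lambda,\qquad|B|\lesssim\omega^2 .
\end{equation}
Indeed $|\partial_tq|\le\omega$ and $(1-\chi_j)\lambda^2\rho^{-4}\lesssim1$, which takes care of the contribution of $\q L$. In the differential of (\ref{terms}), the terms containing $\nabla_xq$ are estimated by (\ref{sharp}) and $|\nabla_xq|\lesssim\lambda\rho^{-2}$:
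\[ |v||\nabla_xq|\lesssim\omega^2\lambda,\qquad|v||\nabla_xq|^2+|D_xv||\nabla_xq|\lesssim\omega^2 . \]
In the remaining terms we use $|v|+|Dv|\lesssim\lambda^{1-\e}$. They contribute $O(\lambda^{2-\e})$ to $B^1,B^2$, and $O(1)$ to $B^0,B$. This proves (\ref{B}).

In particular $B^\alpha$ is bounded on $\q K$. Each derivative of $q$, $v$, $V$, $B^\alpha$ and $B$ is bounded there by a power of $1/\lambda(t)$.

Although $V$ is of size $\lambda^{-2}$, the linear flow loses only a fixed power of $\lambda$.

\begin{prop}\label{lin}
There exist $C_0,T_0>0$ with the following property. Let $T'\le T_0$ and $M\ge C_0$. Let $h$ be a smooth section on $[0,T']\times\R^2$, supported in $\q K$ and vanishing for $t$ near $0$. If $\|\q Ph(t)\|_{L^2}\le\lambda(t)^M$ for $t\le T'$, then
\[ \int_0^t\|h(t')\|_{L^2}^2\,dt'\le C_M\lambda(t)^{2(M-C_0)}\qquad(t\le T'), \]
with $C_M$ independent of $h$ and $T'$.
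\end{prop}

\begin{proof}
Extend $F=\q Ph$ by zero for $t>T'$, and $h$ by solving $\q Ph=0$. The extension is supported in $\q K$, of class $C^1$, and smooth on each side of $t=T'$. This suffices for the computations below.

\medskip
\emph{Step 1: a time function adapted to all the solitons.} On $\q K$, each $t_j$ is comparable to $t$. Let $\vartheta$ be a smooth probability density with mean $1$, supported close to $1$, and set
\[ s(t,x)=\int\min_{j\in A}(\theta_jt_j)\prod_{j\in A}\vartheta(\theta_j)\,d\theta_j . \]
This function is smooth near $\q K\setminus\{0\}$, homogeneous of degree one and comparable to $t$. If the support of $\vartheta$ is small enough, then $s=t_j$ on $U_j$.

The vector field $N^\alpha=\partial^\alpha s$ is a combination of the $\partial_{t_j}$ with nonnegative coefficients, whose sum is close to $1$. So it is uniformly timelike. It equals $\partial_{t_j}$ on $U_j$, and $|\partial N|\lesssim1/s$.

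Let $\Sigma_s$ be the level sets of $s$ in $\q K$, with the measure $d\mu$ defined by $dt\,dx=ds\,d\mu$. In $U_j$, $d\mu=dx_j$. From now on $\lambda=\lambda(s)$ and $\omega=\omega(s)$, which agrees with our convention in each $U_j$. Put $m=\min(4\omega\rho,1)$ in the $U_j$ and $m=1$ elsewhere, and
\[ \q Y(s)=\int_{\Sigma_s}\big(|D_Nh|^2+m^2|Dh|^2+\omega^2|h|^2\big)d\mu, \]
where $|Dh|^2=\sum_\alpha|D_\alpha h|^2$. Since $m\ge\omega\lambda$, (\ref{B}) gives
\begin{equation}\label{src}
\|D^\alpha D_\alpha h-Vh\|_{L^2(\Sigma_s)}\lesssim\omega\q Y^{1/2}+\|F\|_{L^2(\Sigma_s)} .
\end{equation}

\medskip
\emph{Step 2: the energy.} Define
\[ \Theta_{\alpha\beta}=D_\alpha h\cdot D_\beta h-\tfrac12\eta_{\alpha\beta}\big(D^\gamma h\cdot D_\gamma h+V|h|^2\big),\qquad
X=N+\sum_j\omega\,\chi(8\omega x_j)\,x_j\cdot\nabla_{x_j}. \]
As $s\omega\to\infty$, the $j$th term of the sum is supported where $\chi_j=1$. Its coefficients have size at most $m/4$, so $\|D_Xh\|_{L^2(\Sigma_s)}\lesssim\q Y^{1/2}$. Let
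\[ \q E(s)=\int_{\Sigma_s}\big(\Theta(X,N)+200\,\omega^2|h|^2N^\alpha N_\alpha\big)d\mu . \]
Outside the $U_j$ we have $V=0$ and $X=N$, so $\Theta(X,N)\gtrsim|Dh|^2$. In $U_j$,
\[ \Theta(X,N)\ge\tfrac12\big(|D_th|^2+|D_xh|^2-4\lambda^2\rho^{-4}|h|^2\big)-\tfrac14m|D_xh||D_th| . \]
By Lemma \ref{coer} with $\beta=4\omega$, the integral of this quantity over the disc $\Sigma_s\cap U_j$ is at least
\[ \int_{\Sigma_s\cap U_j}\Big(\frac38|D_th|^2+\frac18m^2|D_xh|^2-160\,\omega^2|h|^2\Big)d\mu . \]
Hence $\q Y\lesssim\q E$.

\medskip
\emph{Step 3: variation of the energy.} By the divergence theorem, $\q E'(s)$ is the integral over $\Sigma_s$ of $\partial^\alpha(\Theta_{\alpha\beta}X^\beta+200\,\omega^2|h|^2N_\alpha)$. By (\ref{lam}), the second term contributes $O(\omega\q Y)$. For the first,
\begin{align*}
\partial^\alpha(\Theta_{\alpha\beta}X^\beta)={}&(D^\alpha D_\alpha h-Vh)\cdot D_Xh+X^\beta D^\alpha h\cdot[D_\alpha,D_\beta]h-\tfrac12\mathrm{div}(VX)|h|^2\\
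&+\big(\partial^\alpha X^\beta-\tfrac12(\mathrm{div}X)\eta^{\alpha\beta}\big)D_\alpha h\cdot D_\beta h .
\end{align*}
The first term on the right is controlled by (\ref{src}).

In the region $|x_j|\le1/(8\omega)$ we have $X=\partial_t+\omega x\cdot\nabla$ in the rest frame. Hence $Xq=0$, $\mathrm{div}X=2\omega$ and $XV=-2\omega V$. The second term vanishes there by (\ref{curv}), and so does the third. In the fourth, the terms $|D_xh|^2$ cancel, and there remains
\[ \omega'(x\cdot D_xh)\cdot D_th-\omega|D_th|^2=O\big(\omega(m^2|D_xh|^2+|D_th|^2)\big). \]

Outside these regions we have $m\ge1/2$, $|\partial X|\lesssim\omega$ and $|\partial q|+|V|+|\partial V|\lesssim1$. So the last three terms are $O(\omega(m^2|Dh|^2+|h|^2))$ there.

Altogether, for some constant $C_1$,
\[ \q E'\le C_1\frac{\lambda'}{\lambda}\q E+\|F\|_{L^2(\Sigma_s)}^2 . \]

\medskip
\emph{Step 4: integration.} Let $C$ be such that $t/C\le s\le Ct$ on $\q K$. By (\ref{lam}), $\lambda(s)\gtrsim\lambda(t)^2$ there. Since $\q E$ vanishes for small $s$, we get for $M\ge C_1$
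\[ \q E(s_1)\le\iint_{s\le s_1}\lambda(s)^{-C_1}|F|^2\,dt\,dx\lesssim\lambda(Cs_1)^{2M-2C_1}. \]
Finally,
\[ \int_0^t\|h\|_{L^2}^2\,dt'\lesssim\int_0^{Ct}\q E\,ds\lesssim\lambda(C^2t)^{2M-2C_1}. \]
By (\ref{lam}), we may take $C_0=C_1+1$.
\end{proof}

For higher derivatives we return to the coordinates $(t,x)$, with $\lambda=\lambda(t)$. Set
\[ \|h\|_k=\sum_{i\le k}\|D_x^ih\|_{L^2}+\sum_{i<k}\|D_x^iD_th\|_{L^2}. \]

\begin{lem}\label{high}
For each $k\ge1$ there is $n_k$ such that every smooth section $h$, supported in $\q K$ and vanishing for $t$ near $0$, satisfies
\begin{equation}\label{hk}
\|h(t)\|_k\lesssim_k\int_0^t\Big(\lambda^{-n_k}\|h\|_{k-1}+\sum_{i<k}\|D_x^i\q Ph\|_{L^2}\Big)dt'.
\end{equation}
Moreover, if $\|h\|_3$ is smaller than an absolute constant, then $\q R(h)=\q W(v+h)-\q W(v)-\q Ph$ satisfies
\begin{equation}\label{rk}
\sum_{i<k}\|D_x^i\q R(h)\|_{L^2}\lesssim_k\lambda^{-n_k}\|h\|_3\|h\|_k .
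\end{equation}
\end{lem}

\begin{proof}
For $i<k$, apply $D_x^i$ to $\q Ph$, multiply by $D_x^iD_th$ and integrate. By (\ref{curv}), the commutator $[D_x^i,D^\alpha D_\alpha]$ has order at most $i$ and contains at most one time derivative, and $[D_x^i,D_t]$ has order at most $i-1$. The commutators, the terms coming from $V$ and $B$, and those in which a derivative falls on $B^\alpha$, therefore contribute $O(\lambda^{-n_k}\|h\|_{k-1}\|h\|_k)$. The only other term is $B^\alpha D_x^iD_\alpha h$, which contributes $O(\|h\|_k^2)$ since $B^\alpha$ is bounded. Gronwall's lemma gives (\ref{hk}).

The remainder $\q R$ is a smooth function of $(t,x,h,Dh)$, vanishing to second order at $(h,Dh)=0$, and each of its derivatives is bounded by a power of $1/\lambda$. The Kato and Sobolev inequalities give $\|(h,Dh)\|_{L^\infty}\lesssim\|h\|_3$. Covariant and ordinary Sobolev norms are equivalent up to powers of $\lambda$. So (\ref{rk}) is the usual Moser estimate.
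\end{proof}

\section{Proofs of Theorem \ref{th1} and Corollaries \ref{cor1} and \ref{cor2}}

\begin{proof}[Proof of Theorem \ref{th1}]
\emph{Step 1: an exact solution near the origin.} Fix $A$. The error $\Psi=\q W(v)$ is supported in $\q K$ and belongs to $S^\infty$. The same holds for $\Psi_\tau=(1-\chi(t/\tau))\Psi$, uniformly in $\tau>0$. Consider the problem
\[ \q Ph=-\Psi_\tau-\q R(h),\qquad h=0\ \text{ for }t\le\tau . \]
In an orthonormal frame of $q^\perp$, this is a semilinear wave system with smooth coefficients. It has a smooth solution supported in $\q K$, which continues as long as $\|h\|_3$ remains small.

Suppose that on $[0,T']$ the norm $\|h\|_3$ is small and at most $K\lambda^M$. By (\ref{rk}), $\sum_{i<3}\|D_x^i\q Ph\|_{L^2}\lesssim\lambda^{2M-n_3}$. Apply Proposition \ref{lin}, and then (\ref{hk}) for $k=1,2,3$. We find a fixed number $n_*$ such that, if $M\ge n_*$,
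\begin{equation}\label{boot}
\|h\|_3\le C_{M,K}\,\lambda^{2M-n_*}\quad\text{on }[0,T'],
\end{equation}
with a constant independent of $\tau$ and $T'$.

Take $K=1$, $M=n_*+1$, and $T$ small, with $C_{M,1}\lambda(T)\le1/2$. By continuity, $h$ exists on $[0,T]$ and $\|h\|_3\le\lambda^{n_*+1}$ there, for every $\tau$. Iterating (\ref{boot}) gives $\|h\|_3\lesssim_M\lambda^M$ for all $M$. In particular $\lambda^{-n_k}\|h\|_3$ is bounded. So (\ref{hk}), (\ref{rk}), Gronwall's lemma and induction on $k$ give $\|h\|_k\lesssim_{k,M}\lambda^M$ for all $k$ and $M$. The equation yields the same bounds for all time derivatives.

These bounds are uniform in $\tau$. By the Arzel\`a--Ascoli theorem, along a sequence $\tau\to0$ we obtain a section $h_A\in S^\infty$, supported in $\q K$, with $\q W_A(v_A+h_A)=0$. Then
\[ u_A=v_A+h_A+\big(1-|v_A+h_A|^2\big)^{1/2}q_A \]
is a smooth wave map on $\{t\ge0,\ 0<R<R_0\}$ for some $R_0>0$, and $u_A-q_A\in S_A^{1,1}$.

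\medskip
\emph{Step 2: the radiation.} By compatibility, $v_A(0,\cdot)$ does not depend on $A$, and $\partial_tu_A(0,\cdot)=0$. The function $v_A(0,\cdot)$ is smooth and vanishes to infinite order at $0$. For small $r>0$, set
\[ v^*=\chi(x/r)\,v_A(0,x),\qquad u^*=v^*+(1-|v^*|^2)^{1/2}p . \]
The energy of $u^*$ tends to $0$ with $r$.

Let $w$ be the wave map with data $(u^*,0)$, and reduce $T$ so that $T\le r/4$ and $w$ is smooth on $[0,T]\times\R^2$. By finite speed of propagation, $u_A=w$ for $t\le|x|\le r-t$. We extend $u_A$ by $w$ to the whole region $|x|\ge t$. This proves (i).

\medskip
\emph{Step 3: asymptotics.} As $t\to0$, $(w,w_t)(t)\to(u^*,0)$ in $(\dot H^1\cap L^\infty)\times L^2$. On $\{|x|\le t\}$, the energy of $u^*$ tends to $0$ and $u^*$ tends uniformly to $p$. On the same set, $u_A-q_A$ and its first derivatives tend uniformly to $0$. It remains to compare $q_A$ with the sum of the solitons.

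Outside the discs $|x-\ell_jt|\le\lambda_j(t)^{1/2}$, both $q_A$ and the solitons tend uniformly to $p$. Their first derivatives are $O(\lambda^{1-\e}\sum_j|x-\ell_jt|^{-2})$ there, and so tend to $0$ in $L^2$.

In the $j$th disc, $q_A=Q_j((x-\ell_jt)/\lambda(t_j))$ and $t_j=t/\gamma_j+O(\lambda_j(t)^{1/2})$. Hence $\lambda(t_j)/\lambda_j(t)\to1$ uniformly. The part of $\partial q_A$ in which the derivative falls on $\lambda(t_j)$ is $O(\omega)$, and tends to $0$ in $L^2$ of the disc. After rescaling by $\lambda_j(t)$, the remaining part converges in $L^2$ to the corresponding derivative of the soliton, by dominated convergence. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
In (ii), the distances between the centers, and from the centers to the light cone, are comparable to $t\gg\lambda_j(t)$. So $u_A$ concentrates
\[ (E,P,d)=\sum_{j\in A}\big(4\pi\gamma_j,\ 4\pi\gamma_j\ell_j,\ \det O_j\big). \]
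Take $J=|d|$ if $|d|\ge2$, $J=3$ if $|d|=1$, and $J=2$ if $d=0$. Choose the $O_j$ so that $\sum\det O_j=d$. By assumption, $(E^2-|P|^2)^{1/2}=4\pi J\gamma$ for some $\gamma>1$.

If $P=0$, take $J$ speeds equally spaced on the circle $(1-|\ell|^2)^{-1/2}=\gamma$. In general, apply to the unit timelike vectors $\gamma(1,\ell_j)$ so obtained a boost which sends $(4\pi J\gamma,0)$ to $(E,P)$. The speeds remain distinct, and Theorem \ref{th1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix $E>8\pi n$. For $1\le i\le n$, let $A_i$ consist of $2i$ solitons, half of degree $1$ and half of degree $-1$, with speeds equally spaced on the circle $(1-|\ell|^2)^{-1/2}=E/(8\pi i)$. All these speeds are distinct, and each $A_i$ has total energy $E$, momentum $0$ and degree $0$. Apply Theorem \ref{th1} and set
\[ u^i(t,x)=u_{A_1}(-t,x)\ \text{ for }t\le0,\qquad u^i(t,x)=u_{A_i}(t,x)\ \text{ for }t\ge0 . \]
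These maps are distinct, since $u^i$ has $2i$ bubbles as $t\to0^+$. The wave map $w$ with data $(u^*,0)$ is even in $t$, and $u^i=w$ for $|x|\ge|t|$. So $u^i$ is smooth except at the origin. By (ii) and the conservation laws on each side of $t=0$, its energy, momentum and degree take the same values at all $t\ne0$.

For finite energy maps into $\Sp$, (\ref{wm}) is equivalent to $\partial^\alpha(u\times\partial_\alpha u)=0$. This equation and the conservation law for the stress-energy tensor hold classically for $t\ne0$, and the currents are bounded in $L^\infty_tL^1_{\mathrm{loc}}$. So it suffices to check that their time components have the same limits, as measures, for $t\to0^+$ and $t\to0^-$.

From both sides, $u^i\times\partial_tu^i\to0$ in $L^1_{\mathrm{loc}}$, because $w_t(0)=0$ and the $L^1$ norm on $\{|x|\le|t|\}$ is $O(|t|)$. From both sides, the energy density tends to $\frac12|\nabla u^*|^2+E\delta_0$ and the momentum density tends to $0$. This completes the proof.
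\end{proof}

\begin{thebibliography}{99}

\bibitem{CKM} R.~C\^ote, C.~E.~Kenig and F.~Merle, \emph{Scattering below critical energy for the radial 4D Yang-Mills equation and for the 2D corotational wave map system}, Comm. Math. Phys. 284 (2008).

\bibitem{DJKM} T.~Duyckaerts, H.~Jia, C.~Kenig and F.~Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018).

\bibitem{DKMM} T.~Duyckaerts, C.~Kenig, Y.~Martel and F.~Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).

\bibitem{Gri} R.~Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017).

\bibitem{Jen} J.~Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019).

\bibitem{JK} J.~Jendrej and J.~Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, arXiv:2501.08396.

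\bibitem{JL} J.~Jendrej and A.~Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, arXiv:2106.10738.

\bibitem{JLR} J.~Jendrej, A.~Lawrie and C.~Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{JYZ} J.~Jendrej, Y.~Yin and L.~Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}, arXiv:2607.04952.

\bibitem{Kad} I.~Kadar, \emph{Smooth finite time singularity formation without quantization}, arXiv:2603.14985.

\bibitem{KK} I.~Kadar and L.~Kehrberger, \emph{A note on exterior stability of isolated singularity formation for nonlinear wave equations}, arXiv:2602.03963.

\bibitem{KMS} J.~Krieger, S.~Miao and W.~Schlag, \emph{A stability theory beyond the co-rotational setting for critical wave maps blow up}, arXiv:2009.08843.

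\bibitem{KP} J.~Krieger and J.~M.~Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST} J.~Krieger, W.~Schlag and D.~Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).

\bibitem{LM} R.~B.~Lockhart and R.~C.~McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).

\bibitem{MM} Y.~Martel and F.~Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{Mer} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{Pil} M.~Pillai, \emph{Infinite time blow-up solutions to the energy critical wave maps equation}, arXiv:1905.00167.

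\bibitem{RR} P.~Rapha\"el and I.~Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang-Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012).

\bibitem{RSz} P.~Rapha\"el and J.~Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).

\bibitem{RS} I.~Rodnianski and J.~Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).

\bibitem{ST} J.~Sterbenz and D.~Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).

\bibitem{Str} M.~Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003).

\end{thebibliography}

\end{document}
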